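\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BPI}{\mathrm{BPI}}
\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\AC}{\mathrm{AC}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\rng}{\mathrm{rng}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\bv}[1]{\lVert #1\rVert}

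\title{On $\mathrm{BPI}$, Countable Unions, and Injective Hulls of Symmetric Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Boolean prime ideal theorem ($\BPI$) is consistent with the real line being a countable union of countable sets. We also prove, from an inaccessible cardinal, that $\BPI+\DC$ can hold in a model with exactly the sets of ordinals of a Solovay model. Such a model has no $\omega_1$-sequence of distinct reals, and from larger cardinals its $\omega_1$ can be made measurable or supercompact. Both results come from one general construction. If the Boolean algebra of any symmetric system is replaced by its equivariant injective hull, then $\BPI$ holds in the new symmetric extension. No Ramsey theorem is involved. When the filter of subgroups has a base of normal subgroups, a wellordered family from the old model has a choice function in the new one only if the old model could already select finite subsets. In the opposite direction, we show that $\BPI$ and a wellordering of the reals imply the countable union theorem for arbitrary sets.
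\end{abstract}
\maketitle

\section{Introduction}

The Boolean prime ideal theorem ($\BPI$) states that every nontrivial Boolean algebra has an ultrafilter. Over $\ZF$ it is the compactness theorem of logic, and it allows any number of choices from finite sets. How much can it say about choices from infinite sets? The most basic consequence of such choices in analysis is that $\R$ is not a countable union of countable sets. Feferman and L\'evy \cite{FL} showed that $\ZF$ does not prove this. We show that $\ZF+\BPI$ does not prove it either. This is an instance of a general method for adding $\BPI$ to a model while retaining its failures of choice.

Halpern and L\'evy \cite{HL} separated $\BPI$ from the axiom of choice ($\AC$) by verifying it in the Cohen model, with the help of the Halpern--L\"auchli theorem. Pincus \cite{Pin} added dependent choice ($\DC$), and Stefanovi\'c \cite{Ste} treated the generalized Cohen models. For permutation models, Blass \cite{Bla86,Bla11} showed that $\BPI$ amounts to a Ramsey property of the filter of subgroups. Ransom \cite{Ran}, whose paper is our starting point, found a sufficient condition of the same kind for symmetric extensions. He raised the prospect of new reasons for $\BPI$ to hold in such models, and of new independence theorems resulting from them. Recently Zapletal \cite{Zap}, following work with Kowalczyk \cite{KZ}, used intersection models to obtain $\DC+\BPI$ without a Vitali set. His proof of $\BPI$ needs a forcing that preserves an ultrafilter on $\omega$, so it does not apply to L\'evy collapses.

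Each of these arguments checks that a particular model happens to satisfy $\BPI$. We instead start with an arbitrary symmetric system and enlarge its Boolean algebra, leaving the group and the filter alone. One can always get $\BPI$ by forcing $\AC$, so what matters is how little the enlargement adds. Below, $\B^H$ is the algebra of $H$-fixed elements of $\B$. A \emph{multiple choice function} selects a nonempty finite subset of each set in a family.

\begin{theorem}\label{A}
Let $N$ be a symmetric extension of $V\vDash\ZFC$ by a system $\langle\B,\cG,\cF\rangle$. The action of $\cG$ extends to a complete Boolean algebra $\E\supseteq\B$ so that $\langle\E,\cG,\cF\rangle$ gives a symmetric extension $N^*\supseteq N$ satisfying $\BPI$. If $\cF$ has a base of normal subgroups of $\cG$, then in addition:
\begin{enumerate}[label=(\roman*)]
\item every set of ordinals in $N^*$ lies in an extension of $V$ by a forcing of size at most $|\B^H|^{|\cG/H|}$, for some $H$ in that base;
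\item a wellordered family in $N$ has a choice function in $N^*$ if and only if it has a multiple choice function in $N$.
\end{enumerate}
\end{theorem}

Clause (ii) is best possible, because a family with a multiple choice function in $N$ has a choice function in every outer model of $\BPI$. Applying the theorem to collapsing algebras gives our main independence results.

\begin{theorem}\label{B}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\ZF$ is consistent, then so is $\ZF+\BPI+{}$``$\R$ is a countable union of countable sets.'' In particular, $\BPI$ is consistent with every set of reals being Borel.
\item If $\kappa$ is inaccessible, then some symmetric extension satisfies $\DC+\BPI$ and has the same sets of ordinals as a Solovay model at $\kappa$. It has no $\omega_1$-sequence of distinct reals. If $\kappa$ is measurable, or supercompact, then so is $\omega_1$ in this model.
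\end{enumerate}
\end{theorem}

Without $\BPI$, the models in (ii) go back to Solovay \cite{Sol}, Jech \cite{Jec68} and Takeuti \cite{Tak}. Henle, Mathias and Woodin \cite{HMW} showed how to add one ultrafilter on $\omega$ without adding sets of ordinals, and Larson and Zapletal \cite{LZ} added many other particular objects to the Solovay model in this way. In (ii), every Boolean algebra of the final model has an ultrafilter.

Our last theorem shows that the failure of choice for reals in Theorem \ref{B}(i) is forced on us. Under $\BPI$, the countable union theorem cannot fail anywhere unless $\R$ fails to be wellorderable.

\begin{theorem}[$\ZF+\BPI$]\label{C}
If $\R$ is wellorderable, then every family of nonempty countable sets has a choice function, and every countable union of countable sets is countable.
\end{theorem}

\subsection{Outline}
Section 2 fixes notation and lists the standard facts that we use. Section 3 constructs $\E$ and proves $\BPI$ in $N^*$. Section 4 proves the two preservation clauses of Theorem \ref{A}. Section 5 proves Theorem \ref{B}, and does not depend on subsection 4.2. Section 6 proves Theorem \ref{C} and shows that some models of $\ZF$ have no extension satisfying $\BPI$ with the same ordinals. It uses no forcing and can be read on its own. Section 7 collects open questions.

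\section{Preliminaries}

\subsection{Symmetric Extensions}
We refer to \cite{Jec73} for background. The ground model $V$ satisfies $\ZFC$. As usual, we speak as if it were countable and transitive.

A \emph{symmetric system} $\langle\B,\cG,\cF\rangle$ consists of a complete Boolean algebra $\B$, a group $\cG$ acting on $\B$ by automorphisms, and a filter $\cF$ of subgroups of $\cG$ that is closed under conjugation. A name is a set of pairs $\langle b,\dot y\rangle$ with $b\in\B$ and $\dot y$ a name. The group acts on names, and $\sym(\dot x)$ denotes the stabilizer of $\dot x$. We put $\dot x\in\HS$ if $\sym(\dot x)\in\cF$ and $\rng(\dot x)\subseteq\HS$, and we write $\HS_\B$ when the algebra needs to be shown.

For a generic $G$, the \emph{symmetric extension} $N=\{\dot x^G\mid\dot x\in\HS\}$ is a transitive model of $\ZF$. Boolean values obey the symmetry lemma $\gamma\bv{\varphi(\dot x)}=\bv{\varphi(\gamma\dot x)}$. For a set $D$ of names, $D^\bullet$ is the name $\{1\}\times D$.

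The following standard facts hold for every $H\in\cF$.
\begin{enumerate}[label=(F\arabic*)]
\item $\B^H$ is a complete subalgebra of $\B$, and $V[G\cap\B^H]\subseteq N$. A set of ordinals with an $H$-fixed name $\dot x$ lies in $V[G\cap\B^H]$, since each $\bv{\check\xi\in\dot x}$ belongs to $\B^H$.
\item If $D\in V$ is a set of $H$-fixed names in $\HS$, then the map $\dot y\mapsto\dot y^G$ on $D$ belongs to $N$. In particular, its range is wellorderable in $N$.
\item A set defined in $N$ by a given formula, from parameters with $H$-fixed names in $\HS$, has an $H$-fixed name in $\HS$ that does not depend on $G$.
\end{enumerate}
Since $\bv{\varphi(\dot x)}$ is fixed by $\sym(\dot x)$, we may redefine $\dot x$ to be a ground model set below the complement of this value without leaving $\HS$. So we may assume, for example, that a name for a nontrivial Boolean algebra is forced by $1$ to be one.

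\subsection{Boolean Algebras With a Group Action}
For a group $H$, an \emph{$H$-algebra} is a Boolean algebra on which $H$ acts by automorphisms. An \emph{$H$-homomorphism} is a Boolean homomorphism that commutes with the action. Homomorphisms are only required to preserve the finite operations, and groups carry no topology.

\begin{definition}
An $H$-algebra $\E$ is \emph{$H$-injective} if, whenever $A_0$ is an invariant subalgebra of an $H$-algebra $A$, every $H$-homomorphism $A_0\to\E$ extends to an $H$-homomorphism $A\to\E$.
\end{definition}

\begin{theorem}[Sikorski, \cite{Sik}; $\ZFC$]\label{sikorski}
A homomorphism from a subalgebra of a Boolean algebra $A$ into a complete Boolean algebra extends to $A$.
\end{theorem}

\subsection{Consequences of $\BPI$}
We use that $\BPI$ is equivalent over $\ZF$ to the compactness theorem for propositional logic, and that it implies choice for families of nonempty finite sets \cite{Jec73}. The \emph{Borel sets} are the members of the least $\sigma$-algebra containing the open sets.

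\section{The Injective Hull of a Symmetric System}

A name for an ultrafilter on $\dot A$ is essentially a homomorphism that assigns a truth value to each name for an element of $\dot A$. Bell \cite{Bel} used this correspondence to study the strength of Sikorski's theorem. The name is symmetric when the homomorphism is equivariant. We therefore look for an algebra of truth values that satisfies an equivariant Sikorski theorem and stays as close as possible to a given $\B$.

\subsection{Constructing the Hull}
We work in $V$. The following definition says what ``close'' means.

\begin{definition}\label{essential}
Let $\B$ be an invariant subalgebra of a $\cG$-algebra $\E$. Then $\E$ is an \emph{essential extension} of $\B$ if for every nonzero $e\in\E$ there are a finite $F\subseteq\cG$ and an $a\in\B$ with
\[
0<a\leq\bigvee_{\gamma\in F}\gamma e.
\]
Equivalently, every nonzero $\cG$-invariant ideal of $\E$ contains a nonzero element of $\B$.
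\end{definition}

Thus a $\cG$-homomorphism on $\E$ that is one-to-one on $\B$ is one-to-one on $\E$.

The next lemma is the classical construction of an injective hull; see \cite{Ban} for equational classes and \cite{Ham} for an equivariant version in operator algebras. For $\B=\{0,1\}$ it gives the clopen algebra of Ellis' universal minimal flow \cite{Ell}. We include a proof because we need injectivity for all subgroups at once.

\begin{lemma}\label{hull}
Every complete $\cG$-algebra $\B$ has a complete essential extension $\E$ that is $H$-injective for every subgroup $H$ of $\cG$.
\end{lemma}
\begin{proof}
Let $J$ be the complete algebra of all functions $f:\cG\to\B$, with the action $(\gamma f)(\delta)=f(\gamma^{-1}\delta)$. Identify $b\in\B$ with the function $\delta\mapsto\delta^{-1}b$. This makes $\B$ an invariant subalgebra of $J$.

We first check that $J$ is $H$-injective. An $H$-homomorphism $A_0\to J$ is the same as a family of homomorphisms $\phi_\delta:A_0\to\B$, for $\delta\in\cG$, such that $\phi_{h\delta}(a)=\phi_\delta(h^{-1}a)$ for all $h\in H$. To extend it to $A\supseteq A_0$, choose one $\delta$ from each coset $H\delta$ and extend $\phi_\delta$ by Theorem \ref{sikorski}. Then define $\phi_{h\delta}$ on $A$ by the same equation.

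By Zorn's lemma, let $\E$ be maximal among the invariant subalgebras of $J$ that are essential extensions of $\B$. Let $I$ be maximal among the invariant ideals of $J$ with $I\cap\B=\{0\}$. Then $J/I$ is an essential extension of $\B$. Also $I\cap\E=\{0\}$, so we may regard $\E$ as a subalgebra of $J/I$.

Extend the inclusion $\E\to J$ to a $\cG$-homomorphism $\psi:J/I\to J$. It is one-to-one on $\B$, hence one-to-one. Its range is therefore an essential extension of $\B$ containing $\E$, and so equals $\E$. Composing $\psi$ with the quotient map gives a $\cG$-homomorphism $r:J\to\E$ that is the identity on $\E$.

The image under $r$ of the join in $J$ of a set $S\subseteq\E$ is the join of $S$ in $\E$, so $\E$ is complete. To extend an $H$-homomorphism into $\E$, extend it as a map into $J$ and compose with $r$.
\end{proof}

We fix such an $\E$ and call it the \emph{hull} of $\B$.

\begin{lemma}\label{regular}
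Every predense subset of $\B$ is predense in $\E$. Hence $\B$ is a complete subalgebra of $\E$.
\end{lemma}
\begin{proof}
Suppose that $D\subseteq\B$ is predense in $\B$, and that a nonzero $e\in\E$ is disjoint from every member of $D$. Take $a$ and $F$ for $e$ as in Definition \ref{essential}. Each $\gamma D$ is predense in $\B$, so in finitely many steps we find $d_\gamma\in D$ with
\[
a'=a\wedge\bigwedge_{\gamma\in F}\gamma d_\gamma\neq0.
\]
Then $a'$ is disjoint from $\gamma e$ for every $\gamma\in F$, although it lies below their join.
\end{proof}

Given a symmetric system $\langle\B,\cG,\cF\rangle$, let $G$ be generic for the hull $\E$, and let $N^*$ be the symmetric extension by $\langle\E,\cG,\cF\rangle$. By Lemma \ref{regular}, $G\cap\B$ is generic for $\B$, and every generic for $\B$ arises in this way. Let $N$ be the extension that it determines for the original system. Since $\HS_\B\subseteq\HS_\E$, we have $N\subseteq N^*$. We keep this notation through section 5.

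\subsection{$\BPI$ in the Extension by the Hull}

\begin{theorem}\label{bpi}
$N^*\vDash\BPI$.
\end{theorem}
\begin{proof}
Let $\dot A\in\HS_\E$ be forced by $1$ to be the underlying set of a nontrivial Boolean algebra whose operations also have names in $\HS_\E$. Let $H\in\cF$ fix all of these names.

In $V$, consider all $\E$-names $a$ with $\bv{a\in\dot A}=1$, whether symmetric or not, and identify $a$ with $a'$ when $\bv{a=a'}=1$. There are only set many classes. With the operations of $\dot A$ they form a Boolean algebra $\mathbf A$, and the action on names makes $\mathbf A$ an $H$-algebra.

For $e\in\E$, let $\iota(e)\in\mathbf A$ be the name that equals $1_{\dot A}$ with value $e$ and $0_{\dot A}$ with value $\neg e$. Then $\iota:\E\to\mathbf A$ is a one-to-one $H$-homomorphism. Because $\E$ is $H$-injective, there is an $H$-homomorphism $\rho:\mathbf A\to\E$ with $\rho(\iota(e))=e$ for all $e$.

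If $e=\bv{a=a'}$, then $a\wedge\iota(e)=a'\wedge\iota(e)$ in $\mathbf A$. Applying $\rho$ gives
\[
\rho(a)\wedge\bv{a=a'}=\rho(a')\wedge\bv{a=a'}.
\]
So whether $\rho(a)\in G$ depends only on $a^G$. Every element of $\dot A^G$ has the form $a^G$ with $a\in\mathbf A$, and $\rho$ is a homomorphism. It follows that
\[
U=\{a^G\mid a\in\mathbf A,\ \rho(a)\in G\}
\]
is an ultrafilter on $\dot A^G$. It is the interpretation of the name
\[
\dot U=\{\langle\,\bv{\dot y=a}\wedge\rho(a),\ \dot y\,\rangle\mid\dot y\in\rng(\dot A),\ a\in\mathbf A\}.
\]
Since $H$ fixes $\dot A$ and commutes with $\rho$, it fixes $\dot U$. Moreover $\rng(\dot U)\subseteq\HS_\E$. Hence $U\in N^*$.
\end{proof}

\section{What the Hull Preserves}

Injectivity gave us $\BPI$. We now use essentiality to limit what else has been added. Throughout this section, $\cF$ has a base of subgroups that are normal in $\cG$. This holds for the Feferman--L\'evy system, though not for Cohen's. We use it as follows: if a normal subgroup $H$ fixes a condition or a name, then $H$ fixes all of its $\cG$-translates.

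\subsection{Sets of Ordinals}
The algebra $\E$ can be much larger than $\B$. By (F1), however, only the algebras $\E^H$ contribute sets of ordinals to $N^*$. The next theorem therefore proves Theorem \ref{A}(i).

\begin{theorem}\label{size}
If $H$ is a normal subgroup of $\cG$, then $|\E^H|\leq|\B^H|^{|\cG/H|}$.
\end{theorem}
\begin{proof}
Both $\B^H$ and $\E^H$ are $\cG$-invariant. We claim that $\E^H$ is an essential extension of $\B^H$. Let $e\in\E^H$ be nonzero, and take $a$ and $F$ as in Definition \ref{essential}. The element $\bigvee_{\gamma\in F}\gamma e$ is fixed by $H$, so it lies above $\bigvee_{h\in H}ha$. By Lemma \ref{regular}, the latter join is a nonzero element of $\B^H$. This proves the claim.

By Theorem \ref{sikorski}, there is a homomorphism $r:\E^H\to\B^H$ that is the identity on $\B^H$. For $e\in\E^H$, the element $\gamma^{-1}e$ depends only on the coset $\gamma H$, so
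\[
e\longmapsto\langle r(\gamma^{-1}e)\mid\gamma H\in\cG/H\rangle
\]
is a well-defined homomorphism. Its kernel is a $\cG$-invariant ideal with no nonzero element of $\B^H$. By the claim, the kernel is trivial.
\end{proof}

\subsection{Choice Functions}
Suppose that a condition of $\E$ decides a value of a choice function. By essentiality, some condition of $\B$ knows that one of finitely many translates of this decision is correct. We turn this information into a finite set by means of a standard observation. Say that $S$ \emph{hits} a family $\cY$ if $S$ meets every member of $\cY$.

\begin{lemma}[$\ZF$]\label{hitting}
Let $\cY$ be a family of sets of size at most $m<\omega$ that is hit by a finite set, and let $k$ be the least size of such a set. Then at most $m^k$ sets of size $k$ hit $\cY$. Their union $Z(\cY)$ is a finite subset of $\bigcup\cY$, and it is nonempty if $\cY$ is.
\end{lemma}
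\begin{proof}
Use induction on $k$, the case $k=0$ being trivial. If $k>0$, fix $Y\in\cY$. A hitting set $S$ of size $k$ contains some $y\in Y$, and $S\setminus\{y\}$ is then a hitting set of least size for $\{Y'\in\cY\mid y\notin Y'\}$. There are at most $m$ possibilities for $y$, and for each of them at most $m^{k-1}$ possibilities for $S\setminus\{y\}$. The last sentence follows, since a hitting set of least size is contained in $\bigcup\cY$.
\end{proof}

\begin{theorem}\label{conservation}
A sequence $\langle x_i\mid i<\lambda\rangle\in N$ has a choice function in $N^*$ if and only if it has a multiple choice function in $N$.
\end{theorem}
\begin{proof}
The direction from right to left follows from $\BPI$ in $N^*$.

For the other direction, let $\dot x\in\HS_\B$ name the sequence and let $\dot f\in\HS_\E$ name a choice function. We may assume that $1$ forces both to be functions with domain $\lambda$. Let $H\in\cF$ be a normal subgroup that fixes both names, and put
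\[
e_0=\bv{\dot f\text{ is a choice function for }\dot x}\in G.
\]
For $i<\lambda$, define $c_i\in\B$ by
\[
c_i=\bigvee\{\bv{\dot w\text{ is a nonempty finite subset of }\dot x(i)}\mid\dot w\in\HS_\B\text{ is fixed by }H\}.
\]

It is enough to show that $e_0\leq c_i$ for all $i$. Indeed, we can then fix in $V$ a wellordered set $D$ of $H$-fixed names in $\HS_\B$ that suffices to attain all of these joins. By (F2), the evaluation map on $D$ is in $N$. So $N$ contains the function that sends $i$ to $\dot w^G$, where $\dot w$ is the first name in $D$ whose value is a nonempty finite subset of $x_i$.

Suppose toward a contradiction that $e_0\wedge\neg c_i\neq0$. Since $e_0$ forces $\dot f(i)\in\dot x(i)$, there is a $\dot y\in\HS_\B$ with
\[
e=e_0\wedge\neg c_i\wedge\bv{\dot f(i)=\dot y}\neq0.
\]
Let $d=\neg c_i\wedge\bv{\dot y\in\dot x(i)}$, so that $d\in\B$ and $e\leq d$. Take $a$ and $F$ for $e$ as in Definition \ref{essential}. Shrink $a$ within $\B$ so that it decides $\gamma d$ for each $\gamma\in F$, and remove from $F$ those $\gamma$ with $a\wedge\gamma d=0$. We now have
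\begin{equation}\label{cover}
0<a\leq\bigvee_{\gamma\in F}\gamma e\qquad\text{and}\qquad a\leq\bigwedge_{\gamma\in F}\gamma d.
\end{equation}

Consider the following $H$-fixed name in $\HS_\B$ for a family of sets of size at most $|F|$:
\[
\dot\cY=\{\langle ha,\{h\gamma\dot y\mid\gamma\in F\}^\bullet\rangle\mid h\in H\}.
\]
Let $G'$ be any generic for $\E$ with $a\in G'$, and let $\cY=\dot\cY^{G'}$, which is nonempty. By normality, $H$ fixes each $\gamma\dot f$ and each $\gamma\dot x$. Suppose that $h\in H$ and $ha\in G'$, and apply $h$ to (\ref{cover}). The first inequality gives a $\gamma\in F$ with
\[
(h\gamma\dot y)^{G'}=(\gamma\dot f)^{G'}(i).
\]
The second gives $(h\gamma\dot y)^{G'}\in(\gamma\dot x)^{G'}(i)$ for every $\gamma\in F$. Hence the finite set $\{(\gamma\dot f)^{G'}(i)\mid\gamma\in F\}$ hits $\cY$, and
\[
\bigcup\cY\subseteq\bigcup_{\gamma\in F}(\gamma\dot x)^{G'}(i).
\]

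By Lemma \ref{hitting}, $Z(\cY)$ is finite and meets $(\gamma\dot x)^{G'}(i)$ for some $\gamma\in F$. The definition of $Z(\cY)$ refers only to $\cY$ and to finite subsets of $\bigcup\cY$, so it is absolute to the symmetric extension by $\B$. By (F3), there is an $H$-fixed name $\dot Z\in\HS_\B$ for $Z(\dot\cY)$, taken to be empty if no finite set hits $\dot\cY$. We can therefore find $\gamma\in F$ and a nonzero $a'\leq a$ in $\B$ forcing that $\dot Z\cap(\gamma\dot x)(i)$ is nonempty and finite.

By the symmetry lemma, $\gamma^{-1}a'$ forces that $(\gamma^{-1}\dot Z)\cap\dot x(i)$ is nonempty and finite. This set has an $H$-fixed name in $\HS_\B$, by normality and (F3). So $\gamma^{-1}a'\leq c_i$. But (\ref{cover}) gives $\gamma^{-1}a'\leq d\leq\neg c_i$, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{A}. As a first application, we determine the countable structures from whose copies $\BPI$ can choose points.

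\begin{corollary}\label{structures}
Let $\mathfrak A$ be a countable structure. If $\Aut(\mathfrak A)$ has a finite orbit, then $\BPI$ implies that every family of copies of $\mathfrak A$ has a choice function. If it has no finite orbit, then some symmetric extension satisfies $\BPI$ and contains an $\omega$-sequence of copies of $\mathfrak A$ with no choice function.
\end{corollary}
\begin{proof}
The image of a finite orbit in a copy of $\mathfrak A$ does not depend on the isomorphism used. This gives a multiple choice function and proves the first statement.

For the second, let $A$ be the universe of $\mathfrak A$, and add Cohen reals $c_{n,a,k}$ for $(n,a,k)\in\omega\times A\times\omega$ with finite conditions. Let $\cG=(\Aut(\mathfrak A)\times\Sym(\omega))^\omega$, with the $n$th factor acting on the indices $(a,k)$ of block $n$. Let $\cF$ be generated by the normal subgroups $H_n$ of elements that are trivial on the blocks below $n$. Put $X_{n,a}=\{c_{n,a,k}\mid k<\omega\}$. The sets $\{X_{n,a}\mid a\in A\}$, with the structure copied from $\mathfrak A$, form a sequence of copies of $\mathfrak A$ in $N$.

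Suppose that $H_n$ fixes $\dot g$, and that $p$ forces $\dot g(n)=\{\dot X_{n,a}\mid a\in s\}^\bullet$ for some nonempty finite $s$. Choose $\sigma\in\Aut(\mathfrak A)$ with $\sigma s\neq s$. Choose $\tau\in\Sym(\omega)$ that moves the set of third coordinates used by $p$ off itself. Applying $(\sigma,\tau)$ in block $n$ sends $p$ to a compatible condition that forces a different value for $\dot g(n)$, which is impossible. So there is no multiple choice function in $N$, and Theorem \ref{conservation} applies.
\end{proof}

\section{$\BPI$ After a L\'evy Collapse}

Fix an uncountable strong limit cardinal $\kappa$ of $V$. Let $\B$ be the completion of the poset of finite partial functions $p:\kappa\times\omega\to\kappa$ with $p(\alpha,n)\leq\alpha$. Thus column $\alpha$ adds a surjection from $\omega$ onto $\alpha+1$. Let $\cG$ be the finite support product of $\kappa$ copies of $\Sym(\omega)$, with the $\alpha$th copy permuting the entries of column $\alpha$. For $\beta<\kappa$, let $H_\beta$ be the normal subgroup of elements that are trivial on the columns below $\beta$. Let $\cF$ be generated by these subgroups. For $\kappa=\aleph_\omega$ this is a version of the Feferman--L\'evy system.

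Let $\E$ be the hull of $\B$, and write $\E_\beta=\E^{H_\beta}$ and $G_\beta=G\cap\E_\beta$. By Theorem \ref{bpi}, $N^*\vDash\BPI$.

\begin{lemma}\label{collapse}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Each $\E_\beta$ has size less than $\kappa$ in $V$. Every set of ordinals in $N^*$ lies in some $V[G_\beta]$.
\item $\omega_1^{N^*}=\kappa$.
\item The sequence of sets $R_\beta=\R\cap V[G_\beta]$, for $\beta<\kappa$, belongs to $N^*$. There it is an increasing sequence of countable sets with union $\R$.
\item In $N^*$, every set is a wellordered union of countable sets.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $b\in\B^{H_\beta}$ and $p\leq b$, then $p\restriction(\beta\times\omega)\leq b$, because the $H_\beta$-translates of $p$ are predense below this restriction. So $|\B^{H_\beta}|\leq2^{|\beta|+\aleph_0}$. Also $|\cG/H_\beta|\leq|\beta|+2^{\aleph_0}$. Since $\kappa$ is a strong limit, Theorem \ref{size} gives $|\E_\beta|<\kappa$. The second statement is (F1).

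(ii) Every ordinal below $\kappa$ is countable in $N$, since $H_{\alpha+1}$ fixes the name for column $\alpha$. By (i), $\kappa$ is a cardinal in every $V[G_\beta]$, and hence in $N^*$.

(iii) Identify reals with subsets of $\omega$. For $f:\omega\to\E_\beta$ in $V$, let $\dot r_f=\{\langle f(n),\check n\rangle\mid n<\omega\}$, and let $D_\beta$ be the set of these names. Then $D_\beta^\bullet$ names $R_\beta$. Since $\E_\beta$ is $\cG$-invariant, all of $\cG$ fixes $D_\beta^\bullet$. So the sequence is in $N^*$.

Each member of $D_\beta$ is fixed by $H_\beta$, and $|D_\beta|<\kappa$. By (F2) and (ii), $R_\beta$ is countable in $N^*$. The union of the sequence is $\R$ by (i).

(iv) Let $\dot X\in\HS_\E$, and enumerate in $V$ the orbits of $\sym(\dot X)$ on $\rng(\dot X)$ as $\langle O_\xi\mid\xi<\lambda\rangle$. Each name $O_\xi^\bullet$ is fixed by $\sym(\dot X)$. So the sets $\dot X^G\cap(O_\xi^\bullet)^G$ form a sequence in $N^*$, and their union is $\dot X^G$.

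If $H_\beta$ fixes one member of $O_\xi$, then it fixes all of them, and $|O_\xi|\leq|\cG/H_\beta|<\kappa$. So each of these sets is countable, again by (F2) and (ii).
\end{proof}

\subsection{When $\kappa$ is Singular}

\begin{theorem}\label{FL}
If $\kappa=\beth_\omega$, then $N^*$ satisfies $\ZF+\BPI$, and in $N^*$ the real line is a countable union of countable sets.
\end{theorem}
\begin{proof}
Let $\kappa_n=\beth_n^V$. By Lemma \ref{collapse}(iii), $\langle R_{\kappa_n}\mid n<\omega\rangle$ is, in $N^*$, a sequence of countable sets with union $\R$.
\end{proof}

In this model every set of reals is a countable union of countable sets, and so is Borel. This proves Theorem \ref{B}(i). In particular, we have reproved that $\BPI$ does not imply $\AC$ without using any partition theorem.

\subsection{When $\kappa$ is Inaccessible}
An inner model $V(\R)$ is a \emph{Solovay model at $\kappa$} if, in some further generic extension, its reals are those of a $\mathrm{Col}(\omega,{<}\kappa)$-extension of $V$. We use Woodin's criterion; see \cite[\S3.1]{Lar}. For $\kappa$ inaccessible in $V$, it says that this holds whenever $\omega_1^{V(\R)}=\kappa$ and every real is generic over $V$ for a forcing of size less than $\kappa$.

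We say that $\omega_1$ is \emph{supercompact} if for every set $X$ there is a countably complete ultrafilter on the countable subsets of $X$ that is fine and normal. \emph{Fine} means that it contains $\{s\mid x\in s\}$ for each $x\in X$. \emph{Normal} means that whenever it contains $A_x$ for each $x\in X$, it contains $\{s\mid(\forall x\in s)\ s\in A_x\}$.

We also use the L\'evy--Solovay theorem \cite{LS} in its usual form. After forcing of size less than $\kappa$, a $\kappa$-complete ultrafilter of $V$ generates a $\kappa$-complete ultrafilter, and a normal fine ultrafilter on $[\lambda]^{<\kappa}$ generates a normal one.

\begin{theorem}\label{Solovay}
If $\kappa$ is inaccessible, then $N^*$ satisfies $\ZF+\DC+\BPI$, has no $\omega_1$-sequence of distinct reals, and has the same sets of ordinals as its inner model $V(\R)$, which is a Solovay model at $\kappa$. If $\kappa$ is measurable, or supercompact, then so is $\omega_1$ in $N^*$.
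\end{theorem}
\begin{proof}
By Lemma \ref{collapse}(i), (ii) and Woodin's criterion, $V(\R)$ is a Solovay model. Each $G_\beta$ is coded by a real over $V$, since $\E_\beta$ is countable in $N^*$. So every set of ordinals of $N^*$ is in $V(\R)$. A wellordered sequence of reals is coded by a set of ordinals, so its range is contained in one of the countable sets $R_\beta$.

\emph{Dependent choice.} Suppose that $\dot X,\dot Q\in\HS_\E$ and that $1$ forces $(\forall y\in\dot X)(\exists z\in\dot X)\ y\,\dot Q\,z$. Let $\dot y\in\rng(\dot X)$, and let $H_\beta$ fix $\dot X$, $\dot Q$ and $\dot y$. For $\beta\leq\delta<\kappa$, put
\[
b_\delta=\bigvee\{\bv{\dot z\in\dot X\wedge\dot y\,\dot Q\,\dot z}\mid\dot z\in\rng(\dot X)\text{ is fixed by }H_\delta\}.
\]
Since $H_\delta$ is normal, $H_\beta$ permutes the names $\dot z$ in this join. So $b_\delta\in\E_\beta$. The $b_\delta$ increase, and their join is at least $\bv{\dot y\in\dot X}$. As $\kappa$ is regular and $|\E_\beta|<\kappa$, they are eventually constant. Hence $\bv{\dot y\in\dot X}\leq b_\delta$ for some $\delta$.

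The terms of the join defining this $b_\delta$ lie in $\E_\delta$. So there is a set $D(\dot y)\subseteq\rng(\dot X)$ of fewer than $\kappa$ names that already attains it. Choose such a set in $V$ for every $\dot y\in\rng(\dot X)$.

Now let $\dot y_0\in\rng(\dot X)$ name an element of $\dot X^G$. Let $D$ be the least set that contains $\dot y_0$ and includes $D(\dot y)$ whenever it contains $\dot y$. Then $|D|<\kappa$, so a single group in $\cF$ fixes every member of $D$. By (F2), $\dot X^G\cap\{\dot y^G\mid\dot y\in D\}$ is wellorderable in $N^*$. It contains $\dot y_0^G$ and a $\dot Q^G$-successor of each of its elements. Taking least successors gives the required $\omega$-sequence.

\emph{Measures.} Let $W\in V$ be a $\kappa$-complete ultrafilter on a set $S$. Every wellordered sequence of subsets of $S$ in $N^*$ lies in some $V[G_\beta]$. By the L\'evy--Solovay theorem, $W$ therefore generates a countably complete ultrafilter $W^*$ in $N^*$. This proves the claim for measurable $\kappa$.

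Let $\kappa$ be supercompact and $X\in N^*$. By Lemma \ref{collapse}(iv), write $X=\bigcup_{\xi<\lambda}X_\xi$ with each $X_\xi$ countable and $\lambda\geq\kappa$. Take $W$ to be normal and fine on $S=([\lambda]^{<\kappa})^V$. As above, $W^*$ is closed under diagonal intersections of $\lambda$-sequences from $N^*$. For $s\in S$, the set $\pi(s)=\bigcup_{\xi\in s}X_\xi$ is countable in $N^*$ by $\DC$. The image of $W^*$ under $\pi$ is countably complete and fine.

Suppose that this image contains $A_x$ for every $x\in X$. Then $B_\xi=\{s\in S\mid(\forall x\in X_\xi)\ \pi(s)\in A_x\}$ is in $W^*$ by countable completeness. If $s$ belongs to the diagonal intersection of the $B_\xi$, then $\pi(s)\in A_x$ for every $x\in\pi(s)$. So the image is normal.
\end{proof}

This proves Theorem \ref{B}(ii). The inaccessible cannot be omitted: if $\omega_1$ is regular and there is no $\omega_1$-sequence of distinct reals, then $\omega_1$ is well known to be inaccessible in $L$.

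\section{$\BPI$ When the Reals Are Wellorderable}

We now turn to choices that $\BPI$ does provide. This section takes place in $\ZF+\BPI$. The enumerations of a countably infinite set form a free orbit of $\Sym(\omega)$, so we study the problem of choosing points from free orbits. Compactness is used only in the following lemma. Its second part is the three-coloring argument behind the freeness of the action of a group on its Stone--\v{C}ech compactification.

\begin{lemma}\label{data}
Let a group $\Gamma$ act freely on a set $X$.
\begin{enumerate}[label=(\roman*)]
\item There is a function assigning to each nonempty $Y\subseteq X$ an ultrafilter $u_Y$ on $Y$.
\item There is a function $\chi:(\Gamma\setminus\{1\})\times X\to3$ with $\chi(\gamma,\gamma x)\neq\chi(\gamma,x)$ for all $\gamma$ and $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both are applications of propositional compactness. In (i), any finitely many requirements are met by principal ultrafilters. In (ii), for each $\gamma\neq1$ the graph joining $x$ to $\gamma x$ has no loops and has degree at most $2$. So its finite subgraphs are $3$-colorable.
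\end{proof}

\subsection{Choosing Points From Free Orbits}
For a countable group, $\chi$ labels the points of each orbit by distinct reals. For a larger group, we use choices already made for its subgroups to turn each orbit into a tree. We then use the familiar fact that an ultrafilter on a tree points to a vertex or to an end. An end is described by countably many group elements, which returns us to the countable case.

\begin{theorem}\label{free}
Let $\Gamma$ be a group such that $\Gamma^\omega$ is wellorderable. Then every free action of $\Gamma$ on a set $X$ has a transversal, that is, a set meeting each orbit in exactly one point.
\end{theorem}
\begin{proof}
We may assume that $\Gamma$ is nontrivial and that its underlying set is an ordinal. Let $C$ be a set of ordinals coding the group operation and an enumeration of $\Gamma^\omega$, and let $K=L[C]$. Then $K\vDash\ZFC$, and $K$ contains every $\omega$-sequence from $\Gamma$. In particular it contains every real. In this proof, ``subgroup'' means a subgroup of $\Gamma$ that belongs to $K$, and cardinalities are computed in $K$.

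Using choice in $K$, fix the following:
\begin{itemize}
\item a wellordering of the countable subgroups;
\item for each countable subgroup $\Lambda$, a wellordering of the set of functions $\Lambda\setminus\{1\}\to3$, all of which lie in $K$;
\item for each uncountable subgroup $\Lambda$, a continuous increasing chain $\langle\Lambda_\alpha\mid\alpha<|\Lambda|\rangle$ of subgroups of smaller cardinality, with union $\Lambda$ and with $\Lambda_0=\{1\}$.
\end{itemize}
Fix also the two functions from Lemma \ref{data}. By recursion on $|\Lambda|$, and with no further choices, we define maps $s_\Lambda:X\to X$ that are constant on $\Lambda$-orbits and satisfy $s_\Lambda(x)\in\Lambda x$. The range of $s_\Gamma$ is then a transversal.

Suppose first that $\Lambda$ is countable. Give each $x\in X$ the label $\langle\chi(\gamma,x)\mid\gamma\in\Lambda\setminus\{1\}\rangle$. For $\gamma\in\Lambda\setminus\{1\}$, the labels of $x$ and $\gamma x$ differ at $\gamma$. So we can let $s_\Lambda(x)$ be the unique point of $\Lambda x$ with the least label.

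Now suppose that $\Lambda$ is uncountable, and write $s_\alpha$ for $s_{\Lambda_\alpha}$. Define a graph on $X$ as follows. Whenever $s_{\alpha+1}(x)\notin\Lambda_\alpha x$, join $s_\alpha(x)$ to $s_{\alpha+1}(x)$ by an edge of level $\alpha$. Inside a $\Lambda_{\alpha+1}$-orbit, these edges attach one distinguished $\Lambda_\alpha$-orbit to each of the others by exactly one edge.

By induction on $\alpha$, the edges of level less than $\alpha$ form a spanning tree of each $\Lambda_\alpha$-orbit. At limit stages this uses the continuity of the chain and the finiteness of paths and cycles. Hence the whole graph is a tree on each $\Lambda$-orbit $O$.

Deleting an edge splits $O$ into two parts, exactly one of which is in $u_O$. Direct the edge toward that part. At most one edge leaves any vertex, because the parts lying beyond two different edges at that vertex are disjoint. So each vertex starts a unique maximal directed path. Moreover, on the path between two vertices all edges point toward a single vertex of that path. So any two maximal directed paths in $O$ merge.

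If these paths are finite, they all stop at the same vertex, and we let $s_\Lambda$ take that value on $O$.

Otherwise they are all infinite, and any two have a common tail. Let $\langle x_n\mid n<\omega\rangle$ be one of them. By freeness there are unique $\gamma_n\in\Lambda$ with $x_n=\gamma_nx_0$. The sequence of the $\gamma_n$ lies in $K$, so the path is contained in one orbit of a countable subgroup of $\Lambda$. Let $\Delta$ be the first countable subgroup of $\Lambda$ such that some $\Delta$-orbit $O'$ contains a tail of the path. Neither $\Delta$ nor $O'$ depends on which path was used. Let $s_\Lambda$ take on $O$ the value that $s_\Delta$ takes on $O'$.
\end{proof}

\begin{corollary}\label{injections}
Let $\mu$ be an infinite cardinal whose power set is wellorderable. For every family $\mathcal X$ of sets of size at most $\mu$, there is a function assigning to each $x\in\mathcal X$ an injection of $x$ into $\mu$.
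\end{corollary}
\begin{proof}
Let $X$ be the set of pairs $(x,b)$ such that $x\in\mathcal X$ and $b$ is a bijection from the disjoint union $x\sqcup\mu$ onto $\mu$. The group $\Sym(\mu)$ acts freely on $X$ by composition, with one orbit for each $x$. The set $\Sym(\mu)^\omega$ injects into the power set of $\mu$, so Theorem \ref{free} applies.
\end{proof}

Theorem \ref{C} follows at once from the case $\mu=\omega$.

\begin{remark}
This explains why the hull has to be allowed to add sets of ordinals. Suppose that $\R$ is wellorderable in $N$, and that $N$ has a sequence of nonempty countable sets with no multiple choice function. By Theorem \ref{C}, any outer model of $\BPI$ in which this sequence has no choice function must contain new reals.
\end{remark}

\subsection{Models That Cannot Be Extended}
Morris \cite{Mor} constructed a model of $\ZF$ in which, for every ordinal $\alpha>0$, some countable union of countable sets has a power set that maps onto $\alpha$. See \cite{Kar20,Kar21} for a modern account by means of a class-length symmetric iteration. Morris observed that no outer model with the same ordinals satisfies $\AC$. The same is true of $\BPI$, so Theorem \ref{A} has no analogue for arbitrary class-length constructions.

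\begin{theorem}
There is a set $Z$ into which every countable union of countable sets injects. Consequently, no outer model of Morris' model with the same ordinals satisfies $\ZF+\BPI$.
\end{theorem}
\begin{proof}
It is enough to treat unions $\bigcup_{n<\omega}x_n$ of countably infinite sets. Let $\Gamma=\Sym(\omega)$ act on the set of pairs $(n,b)$ in which $b:x_n\to\omega$ is a bijection, and take $\chi$ from Lemma \ref{data}. Let $T$ be the set of functions $\Gamma\setminus\{1\}\to3$, and let $t_n(b)\in T$ be the function $\gamma\mapsto\chi(\gamma,(n,b))$. Each $t_n$ is one-to-one.

Given $y$ in the union, let $n$ be least with $y\in x_n$, and send $y$ to
\[
\big(n,\ \{(t_n(b),b(y))\mid b:x_n\to\omega\text{ is a bijection}\}\big).
\]
This is an injection into $Z=\omega\times\mathcal P(T\times\omega)$.

In an outer model of Morris' model with the same ordinals, $\mathcal P(Z)$ would therefore map onto every nonzero ordinal. This contradicts Hartogs' theorem.
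\end{proof}

\section{Future Work and Questions}

Theorem \ref{bpi} holds for every symmetric system, but both proofs in section 4 use a base of normal subgroups. We do not know how much survives without one.

\begin{question}
Does every symmetric extension have an outer model of $\BPI$ that satisfies clause (ii) of Theorem \ref{A}?
\end{question}

It is classical that $\BPI$ yields sets of reals without the Baire property and sets that are not Lebesgue measurable. Theorem \ref{Solovay} shows that it yields no uncountable wellorderable set of reals, but it leaves the third classical regularity property open.

\begin{question}
Is $\ZF+\DC+\BPI$ consistent with every uncountable set of reals having a perfect subset?
\end{question}

Finally, in the model of Theorem \ref{Solovay} the reals are a union of $\omega_1$ countable sets, and so do not map onto $\omega_2$. A different construction would be needed over models of determinacy.

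\begin{question}
If $L(\R)$ satisfies the axiom of determinacy, does it have an extension that satisfies $\BPI$ and has the same sets of ordinals?
\end{question}

\end{document}
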